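# The growth constant of cubic edge-transitive graphs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Graphs are finite, simple and connected, and $\log=\log_2$. The automorphism group of a cubic edge-transitive graph has one of 22 types: 15 semisymmetric Goldschmidt types and 7 arc-transitive Djoković–Miller types. Let $f_{\mathcal C}(n)$ count the graphs of type $\mathcal C$ with at most $n$ vertices.

**Previous results.** Conder and Potočnik [CP, Theorem 7] proved that $n^{a\log n}\le f_{\mathcal C}(n)\le n^{b\log n}$ for large $n$, with unspecified constants $a,b>0$. A lower bound of this shape for 5-arc-transitive graphs is in [PSV].

The underlying problem is to estimate the number $s_n(G)$ of normal subgroups of index at most $n$ in a virtually free group $G$. The growth type $n^{\log n}$ is known [M, L, BS, HL], but to my knowledge the constant was not known even for free groups. For the free group of rank $d$, the known bounds place it between $(d-1)/4$ and $2(d+1)$ [J, L]. Jaikin-Zapirain [J] showed that the number of $d$-generated groups of order $p^m$ lies between $p^{(d-1)m^2/4+o(m^2)}$ and $p^{(d-1)m^2/2+o(m^2)}$; see [PSV, §4].

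**New results.**

**Theorem 1.** The number of cubic edge-transitive graphs with at most $n$ vertices is
$$n^{(1/6+o(1))\log n},$$
and so is the number of semisymmetric ones. If the type $\mathcal C$ has edge-stabilisers of order $c$, then
$$n^{(1/(6c)-o(1))\log n}\le f_{\mathcal C}(n)\le n^{(1/6+o(1))\log n}.$$
The lower bound is sharp for the edge-regular type $\mathrm G_1$ and the arc-regular type $\mathrm{DjM}_1$:
$$f_{\mathrm G_1}(n)=n^{(1/6+o(1))\log n},\qquad f_{\mathrm{DjM}_1}(n)=n^{(1/12+o(1))\log n}.$$

In the census of [CP], type $\mathrm{DjM}_1$ outnumbers type $\mathrm G_1$ by 2522 to 643. By Theorem 1 this ratio tends to $0$. I do not determine the exact constants for the other twenty types.

**Theorem 2.** Let $G$ be free of rank $d\ge2$, or $C_3*C_3$, or the modular group $C_2*C_3$. Put $\chi=d-1$, $1/3$ or $1/6$ respectively. Then
$$s_n(G)=n^{(\chi/2+o(1))\log n}.$$
Moreover, for each prime $p$ there are $p^{(d-1)m^2/2+o(m^2)}$ $d$-generated groups of order $p^m$.

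The earlier lower bounds count subspaces in one central section of a free group. We use many consecutive sections, which together form an almost free module. The upper bound descends a normal series, as in [M, L], but must estimate each step to leading order.

The upper bound uses the following consequences of the classification of finite simple groups. Here $T$ is a nonabelian finite simple group.

* **(S1)** At most two simple groups have any given order. Both $T$ and its Schur multiplier are 2-generated, and the multiplier has order at most $|T|$. Unless $T$ is $A_5$ or $A_6$, twice the 2-part of $|\mathrm{Out}\,T|$ is at most $|T|^{1/3}$. (The relevant orders are tabulated in [At].)
* **(S2)** $\dim H^2(T,V)\le17.5\dim V$ for every $T$-module $V$ over a field [GKKL].
* **(S3)** A completely reducible subgroup of $\mathrm{GL}(e,p^f)$ has at most $3e/2$ composition factors of order $p$ [GGLV].

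## 2. The lower bound

**Proposition 3.** Let $F\trianglelefteq G$ be free of finite rank $r\ge2$, with $Q=G/F$ finite, and put $\chi=(r-1)/|Q|$. Suppose that no nontrivial element of $Q$ acts as a scalar on $U=H_1(F,\mathbb F_p)$. Then at least $p^{(\chi/2-o(1))m^2}$ subgroups $N\le F$ are normal in $G$ and satisfy $|F:N|\mid p^m$. If $G=F$, we may require $|F:N|=p^m$.

*Proof.* Let $R=\mathbb F_pG$ and $I=\ker(R\to\mathbb F_pQ)$. If $x_1,\dots,x_r$ is a basis of $F$, then $I$ is a free right $R$-module on the $x_i-1$. Fix $b$ and put $\Lambda=R/I^b$, so that $\dim\Lambda=|Q|(1+r+\dots+r^{b-1})$.

*Step 1: a large free quotient.* Let $(D_a)$ be the Zassenhaus series of $F$. By Lazard's theorem, the factors $L_a=D_a/D_{a+1}$ form the free restricted Lie algebra on $U$. So $\dim L_a\sim r^a/a$, and the left-normed commutators span a subspace of $L_a$ of codimension $O(r^{a/2})$.

The $Q$-translates of $w=\bigotimes_{0\ne u\in U}u$ are pairwise nonproportional, so those of $w^{\otimes|Q|}$ are linearly independent. Hence some tensor power of $U$ has a nonzero free $\mathbb F_pQ$-summand. Taking further powers, we obtain $U^{\otimes j}$ whose nonfree part has arbitrarily small relative dimension. The commutator map $L_{a-j}\otimes U^{\otimes j}\to L_a$ now shows that $L_a$ is generated as a module by $(1+o(1))r^a/(a|Q|)$ elements.

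For $a\ge b$, the group $M=D_a/D_{a+b}$ is a $\Lambda$-module. The kernel of $M/MI\to L_a$ has dimension $o(r^a/a)$. By Nakayama's lemma, $M$ is a quotient of $\Lambda^h$ with $h\sim r^a/(a|Q|)$. But also
$$\dim M=\sum_{i<b}\dim L_{a+i}\sim h\dim\Lambda,$$
so the kernel of $\Lambda^h\to M$ has dimension $o(h)$.

Group the coordinates of an element of $\Lambda^h$ according to their values. The element lies in the submodule generated by at most $|\Lambda|$ indicator vectors with disjoint supports, and the quotient by this submodule is free. Repeating this $o(h)$ times shows that $M$ maps onto $\Lambda^{h-o(h)}$.

Consequently, for all large $s$, some $D_a$ maps $G$-equivariantly onto $\Lambda^{2s}$ and satisfies $\log_p|F:D_a|\le Cs$. Here $C$ is independent of $b$.

*Step 2: many submodules.* Let $M_0=R^s$, with basis $e_1,\dots,e_s$. Suppose that $M_i$ is free of rank $s+i(r-1)s$, with a basis containing the $s$ elements $e_k(x_1-1)^i$. Map these elements to the standard basis of $(\mathbb F_pQ)^s$, and map the other basis elements arbitrarily. This gives $p^{|Q|i(r-1)s^2}$ distinct kernels $M_{i+1}$.

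Each kernel has a basis consisting of the elements $e_k(x_1-1)^i(x_j-1)$ and the other basis elements, adjusted to lie in the kernel. So the construction continues.

The final module $M_b$ has codimension $bs|Q|$ and contains $M_0I^b$. It determines the whole chain, because $M_i=M_b+\sum_ke_k(x_1-1)^iR$. Thus $\Lambda^s$ has at least $p^{\chi|Q|^2s^2\binom b2}$ submodules of codimension $bs|Q|$.

Pull these back to $D_a$, take $s=\lfloor m/(b|Q|+C)\rfloor$, and let $b$ be large. If $G=F$, the second summand $\Lambda^s$ has quotients of every dimension up to $s\dim\Lambda$, and we use it to make the index exactly $p^m$. ∎

With the upper bound in [J], this proves the assertion about $p$-groups, since a group $H$ arises from at most $|H|^d$ kernels.

## 3. From groups to graphs

Let $\mathcal T$ be the cubic tree, and let $G\le\mathrm{Aut}\,\mathcal T$ have type $\mathcal C$. The graphs of type $\mathcal C$ are the finite simple quotients $\mathcal T/N$, where $N$ acts freely and has normaliser $G$ in $\mathrm{Aut}\,\mathcal T$. Such an $N$ has rank $1+|G:N|/(3c)$, and always $c\le128$.

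**Lower bound.** A cubic edge-transitive graph is 3-connected [W], so for distinct edges $e,e'$ some cycle contains $e$ but not $e'$. Its automorphism group therefore acts faithfully on first homology over every field.

Choose $F_1\trianglelefteq G$ acting freely, with $\mathcal T/F_1$ finite and simple, such that $F_1$ lies in every subgroup of $G$ of index at most $128!$. Put $F_2=F_1^3[F_1,F_1]$. Faithfulness on $F_1/F_2$ gives $O_2(G/F_2)=1$. By [CP, Theorem 9], $F_2$ has a subgroup $F$ of odd index whose normaliser is exactly $G$. Then $O_2(G/F)=1$.

Apply Proposition 3 to $F$, with $p=2$ and $\chi=1/(3c)$. Let $N$ be one of the resulting subgroups, and let $G^*$ be its normaliser. As $|G^*:G|\le128$, the core $G_0$ of $G$ in $G^*$ contains $F$. Now $F/N=O_2(G_0/N)$, so $G^*$ normalises $F$, and $G^*=G$.

Thus $\mathcal T/N$ has type $\mathcal C$. The graph determines $G/N$, so it arises from at most $n^{O(1)}$ subgroups $N$. All the lower bounds in Theorems 1 and 2 are now proved.

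**Upper bound.** Each of the 22 groups $G$ has a subgroup $G_1\cong C_3*C_3$ of index $c$ [CP, Theorem 4]. A normal subgroup $N$ is a union of at most $c$ cosets of $N\cap G_1$, so $N\cap G_1$ determines $N$ up to $n^{O(1)}$ choices. The group of type $\mathrm{DjM}_1$ is $C_2*C_3$. It therefore remains only to prove the upper bound for $s_n(G)$ in Theorem 2.

## 4. Framework for the upper bound

From now on $G$ is as in Theorem 2. In the nonfree cases, $d=2$ and $G=\langle x\rangle*\langle y\rangle$, with $y$ of order 3. Put $\ell=\log n$. Fix an integer $t\ge2$ and put $\varepsilon=1/t$. We shall prove that, for large $n$,
$$\log s_n(G)\le\chi\ell^2/2+O(\varepsilon\ell^2).$$

Constants in $O(\cdot)$ depend only on $d$. The notation $O_\varepsilon(\cdot)$ and the word *bounded* also allow dependence on $\varepsilon$. All series and sections are $G$-invariant. We write $[a,g]=a^{-1}a^g$, and $\dim Y=\log_p|Y|$ for a $p$-group $Y$. For $\mathbb F_pG$-modules put
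$$h^i(W,V)=\dim H^i(G,\mathrm{Hom}(W,V)),\qquad h_g(W,V)=\dim\mathrm{Hom}_{\langle g\rangle}(W,V).$$
If $W$ is simple of dimension $w$, the centralisers of $x$ and $y$ in $\mathrm{End}\,W$ intersect in dimension at most $w$. Hence
$$h_x(W,W)+h_y(W,W)\le w^2+w.\tag{1}$$

### 4.1 Layers

Let $F_0$ be the intersection of the kernels of all homomorphisms $G\to\mathrm{Sym}(2^{t^2})$. Let $q$ be its index and $r$ its rank. Put $e_0=qt$, and put $F=[F_0,F_0]F_0^{\,j}$ with $j=(2^{t^2})!$. As in §3, it suffices to count the normal subgroups $N$ that lie in $F$.

A module is *small* if $F_0$ acts trivially on its composition factors. A simple module that is not small is *large*. A section is *monogenic* if it is generated by the $G$-conjugates of one element.

A *thin layer* is a monogenic section of $F$ centralised by $F_0$; it is abelian. A *regular $p$-layer* is a finite $p$-section $Y$ of $F$, generated by the conjugates of one element of order $p$, of one of two kinds:

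* **(I)** $Y$ is centralised by $F$ and is small.
* **(II)** $Y$ has a unique maximal invariant subgroup $Y_0$, the group $F_0$ centralises $Y_0$, and the *head* $Y/Y_0$ is large.

**Lemma 4.** $F/N$ has a series whose factors are regular layers, thin layers and nonabelian chief factors. The number of factors, plus the sum of the ranks of the thin layers, is $O(\varepsilon\ell)$.

*Proof.* We build the series from the bottom. Suppose first that every element of prime-power order in $F/N$ has normal closure of order less than $2^{t^2}$. Then $F/N$ is centralised by $F_0$ and has bounded order, and we take a chief series.

Otherwise, choose a $p$-element $u$, for some prime $p$, such that $Y=\langle u^G\rangle$ has the least possible order that is at least $2^{t^2}$. Every proper invariant subgroup of $Y$ is generated by invariant subgroups of order less than $2^{t^2}$. It is therefore centralised by $F_0$ and has exponent dividing $j$. So either $F_0$ centralises $Y$, or $Y$ has a unique maximal invariant subgroup $Y_0$. In the latter case, if $Y/Y_0$ is small, then $F_0$ acts on $Y$ through $\mathrm{Hom}(Y/Y_0,Y_0)$, so $F$ centralises $Y$.

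If $Y$ is soluble, it is nilpotent and hence a $p$-group. Put $Y_i=\langle(u^{p^i})^G\rangle$. Take $Y/Y_1$ as a regular layer, and then take $Y_i/Y_{i+1}$ for as long as its dimension is at least $t$. What remains is thin, of rank less than $t$.

If $Y/Y_0=T^k$ is nonabelian, then $Y$ is perfect and $Y_0$ is a quotient of $H_2(T)^k$. By (S1), $Y_0$ consists of at most two thin layers, each of rank at most $q$.

Now pass to the quotient by $Y$ and repeat. There are at most $\ell/t^2$ rounds. Only $o(\ell)$ of them are insoluble, because distinct nonabelian factors have distinct centralisers, and $G$ has finitely many subgroups of each index. The bound follows. ∎

Let $k=\overline{\mathbb F}_p$. For a simple module $W$ write $W\otimes k=\bigoplus_{a\in\mathbb Z/f}W_a$. The $W_a$ are nonisomorphic simple modules of a common dimension $e=e(W)$, and the Frobenius map $\sigma$ sends $W_a$ to $W_{a+1}$.

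Let $Y$ be of kind II with head $W$. As $Y_0$ is central in $Y$, both $Y'$ and $X=Y/Y'$ are elementary abelian. We use three facts.

* **(F1)** Every $G$-map from $Y$ to a small module is trivial.
* **(F2)** $\dim\mathrm{Hom}_G(Y,U)\le(\dim U)/e$ for every module $U$, by counting composition factors of $U$. By Frobenius reciprocity, an $F_0$-trivial quotient of $W\otimes U$ then has dimension at most $q(\dim U)/e$. In particular, $\dim Y'\le q(\dim W)/e$.
* **(F3)** Let $\tilde W_a$ be the preimage of $W_a$ in $X\otimes k$, and put $X^a=[\tilde W_a,F_0]$. Then $\dim X^a\le re$ and $\sigma X^a=X^{a+1}$. Since $[X^a,F_0]=X^a$, the only simple quotient of $X^a$ is $W_a$. By (F1), $\sum_aX^a=X\otimes k$.

In particular, $\dim Y=O_\varepsilon(\dim W)$.

For odd $p$, Baer's formula $ab=a+b+\frac12[a,b]$ functorially turns a $G$-group $E$ of class at most 2 and exponent $p$ into a Lie algebra. Write $E^+$ for its underlying module. This applies to every group of class at most 2 generated by elements of order $p$, and so to every regular layer $Y$. The submodules of $Y^+$ are the invariant subgroups of $Y$.

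### 4.2 Extensions

Fix a finite $G$-module $V$, and write $\mathcal H(L)=\mathrm{Hom}_G(L,V)$ for $L\trianglelefteq G$. These maps take values in $V^L$.

Let $Y=M/L$. Replacing $V$ by $V^L$, assume that $L$ centralises $V$. Pushing out along $\delta\in\mathcal H(L)$ gives an extension $E_\delta$ of $Y$ by $V$ with a $G$-action, and a $G$-map $\iota:M\to E_\delta$ extending $\delta$. Each $m\in M$ acts on $E_\delta$ as conjugation by $\iota(m)$.

Equivariant extensions are classified by the relative cohomology group $\mathcal E(Y,V)=H^2(Y\rtimes G,G;V)$, which is half exact in $V$. There are exact sequences
$$0\to\mathrm{Hom}_G(Y,V)\to\mathcal H(M)\to\mathcal H(L)\to\mathcal E(Y,V),\tag{2}$$
$$0\to H^1(G,Z^1(Y,V))\to\mathcal E(Y,V)\to H^2(Y,V)^G.\tag{3}$$
For (2), an invariant complement to $V$ is normalised by $\iota(M)$, so projection onto $V$ extends $\delta$ to $M$. For (3), the splittings of a split extension form a torsor under $Z^1(Y,V)$.

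**Lemma 5.** Let $V$ be an $\mathbb F_pG$-module.

(a) If $Y$ is a monogenic abelian $p$-group, then $\dim\mathcal E(Y,V)=O(\mathrm{rank}(Y)\dim V)$.

(b) If $Y$ is a $p'$-group or a nonabelian chief factor, then $\dim\mathcal E(Y,V)=O(\dim V)$.

(c) If $J$ is a thin layer and $N\le L\le F$, then $\log|\mathrm{Hom}_G(L,J)|=O(\ell\,\mathrm{rank}\,J)+O_\varepsilon(\log|J|)$.

*Proof.* Suppose that $Y$ is abelian and monogenic, and centralises a finite module $U$. An invariant form on $Y$ is determined by its values against a generator, and $|\mathrm{Ext}(Y,U)|=|\mathrm{Hom}(Y,U)|$. So (3) gives $|\mathcal E(Y,U)|\le|\mathrm{Hom}(Y,U)|^{d+2}$.

In (a) and (b), half exactness lets us take $V$ simple. Part (a) follows, and the $p'$-case of (b) is immediate from (3). If $Y=T^k$ centralises $V$, then $\mathcal E(Y,V)$ embeds in $\mathrm{Hom}_G(H_2(T)^k,V)$, and (S1) applies. Otherwise $V|_Y$ is a sum of nontrivial simple modules. The Künneth formula, (S1) and (S2) then bound the dimensions of $Z^1(Y,V)$ and $H^2(Y,V)$ by $O(\dim V)$.

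For (c), the same estimates give $|\mathcal E(Y,J)|\le|Y|^{(d+2)\,\mathrm{rank}\,J}$ for each chief factor $Y$ of $F/L$. Now apply (2). ∎

Let $A\le\mathcal H(N_i)$ be a subspace, where $N_i$ is a term of the series. For $L\ge N_i$, let $A(L)$ be its preimage in $\mathcal H(L)$. The *increment* of $Y=M/L$ is $\dim A(L)-\dim A(M)$. By (2), it equals the dimension of the image of $A(L)$ in $\mathcal E(Y,V^L)$, minus $\dim\mathrm{Hom}_G(Y,V)$.

Imposing $i$ linear conditions on $A(L)$, and passing to preimages, lowers the increment by at most $i$. Call an error of $O((1+\varepsilon\dim Y)\dim V)$ per layer *negligible*. By Lemma 4, such errors sum to $O(\varepsilon\ell\dim V)$. By Lemma 5, the same bound covers $\dim\mathcal H(F)$ and the increments of all factors other than regular $p$-layers.

We need two further observations.

* **(E1)** If $|Y|$ and $|V|$ are bounded, we may assume that $E_\delta$ is abelian. Indeed, a fixed normal subgroup $F_1$ of bounded index acts trivially on all such extensions. All but boundedly many layers satisfy $M=(M\cap F_1)L$. For these, $E_\delta=\iota(M\cap F_1)V$, and $\iota(M\cap F_1)$ is central. The exceptions contribute $O_\varepsilon(1)$ in total, and we ignore them.
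* **(E2)** Let $p$ be odd and $Y$ abelian. On a space of maps $\delta$ for which $E_\delta$ has class at most 2 and exponent $p$, the class of $E_\delta^+$ in $H^1(G,\mathrm{Hom}(Y,V))$ is linear in $\delta$, by functoriality. If $E_\delta^+=V\oplus Y^*$ as modules, then $[Y^*,\iota(M)]\le Y^*\cap V=0$. So if $V$ is central, $E_\delta$ itself splits equivariantly.

### 4.3 The counting scheme

The *cost* of a choice is the logarithm of the number of possibilities. For each $N$, choose a series as in Lemma 4 and refine its regular layers into chief factors.

First fix the numerical data. These are the kinds, orders and ranks of the factors, the restrictions of the modules to $\langle x\rangle$ and $\langle y\rangle$, and the few further integers per factor used below. This costs $O(\ell\log\ell)$.

For $p\in\{2,3\}$, also fix in advance all $p$-chief factors $W$ with $e(W)\le e_0$, as modules. Each is given by $d$ matrices of size $e$ over $\mathbb F_{p^f}$, so this costs $O_\varepsilon(\ell)$. Let $K_p$ be their common centraliser in $F$. Call a regular $p$-layer $M/L$ *covered* if $M=(M\cap K_p)L$.

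The uncovered layers have total dimension $o(\ell)$. To see this, fix $f_1$. The modules with $f\le f_1$ have a common centraliser whose index is bounded independently of $n$. The others satisfy $\sum e\le\ell/f_1$. So by (S3), $G/K_p$ has $o(\ell)$ composition factors of order $p$. An uncovered layer either has bounded order or has an uncovered head, and the claim follows.

We now choose the terms of the series from the top.

* For a nonabelian factor $M/L=T^k$, we have $L=M\cap\ker(G\to\mathrm{Aut}(T^k))$. As $|\mathrm{Aut}(T^k)|\le|T|^{2k}k!$, these steps cost $O(\ell\log\ell)$ in total.
* Specifying a simple $G/M$-module $W$ costs at most $\min(\ell,d\log^2|W|)\le\sqrt{d\ell}\,\log|W|$. The total is $O(\ell^{3/2})$.
* For a thin layer $J=M/L$, we specify the module and a map $M\to J$. By Lemmas 4 and 5(c), the total cost is $O(\varepsilon\ell^2)$.
* By Lemma 5, choosing the map onto a $p$-chief factor $W$ costs $O(\ell\log|W|)$, and the increment of $W$ is $O(\dim W\dim V)$. So uncovered layers may be ignored in §§6–7.

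It remains to bound the cost of the regular layers.

## 5. Primes that do not divide the torsion

Suppose that $G$ has no element of order $p$. Put $\langle W,V\rangle=h^1(W,V)-h^0(W,V)$. This equals $(d-1)\dim W\dim V$ if $G$ is free, and
$$\dim W\dim V-h_x(W,V)-h_y(W,V)$$
otherwise. The form is symmetric and additive on composition factors. By Cauchy–Schwarz, $\langle V,V\rangle\le\chi(\dim V)^2$.

**Lemma 6.** If $V$ is simple, the increment of a regular $p$-layer $Y=M/L$ is at most $\langle Y,V\rangle$, up to negligible error.

*Proof.* If $L$ does not centralise $V$, the increment is $0\le\langle Y,V\rangle$. Otherwise $M$ centralises $V$. We treat $Y'$ and $X=Y/Y'$ separately. Whenever the extensions are elementary abelian, (2) gives the required bound $h^1-h^0$.

The preimage of $Y'$ in $E_\delta$ is elementary abelian. If $V$ is large, its commutator and power maps vanish because $Y'$ is small. If $V$ is small, the preimage of $Y_0$ is central by (F1), so $E_\delta'$ is central of exponent $p$.

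Now consider extensions $E_\delta$ of $X$. Impose $\delta(u^p)=0$, where $u$ lifts a generator of $X$. For odd $p$, (E2) finishes the proof.

Let $p=2$. If $E_\delta$ is abelian, it is now elementary abelian. If it is not abelian, then $V$ is a quotient of $X\otimes X$, so (E1) handles bounded $X$. If the head has $e>e_0$, then by (F2) we can make $E_\delta$ abelian with negligibly many conditions.

*The remaining case* is kind II, with $e\le e_0$ and $f$ large in terms of $\varepsilon$. A central extension of $X$ by $V$ is determined by its squaring map. So we can write $E_\delta=X\times V$ with a bilinear factor set $\omega$. Let $g\in G$ act by $(u,v)\mapsto(ug,vg+\varphi_g(u))$, and put $\gamma(u,u')=\omega(u,u')+\omega(u',u)$. Then:

1. $\varphi_g$ is a quadratic form with polar form $\omega(ug,u'g)+\omega(u,u')g$;
2. $\varphi_{gh}(u)=\varphi_g(u)h+\varphi_h(ug)$;
3. $\varphi_m(u)=\gamma(\sigma u,\bar m)$ for $m\in M$ with image $\bar m\in X$.

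On $X$ we have $\sigma u=u$. Writing $\sigma u$ makes condition 3 an identity of quadratic forms, so we can extend scalars to $k$.

The *trivial* solutions come from quadratic forms $\psi$: here $\omega$ is the polar form of $\psi$, and $\varphi_g(u)=\psi(ug)+\psi(u)g$. We bound the dimension of the space of solutions modulo trivial ones.

Put $X_a=X^0+\dots+X^{a-1}$ for $0\le a\le f$. Let $U_a$ be the module of additive quadratic forms, that is, Frobenius-semilinear maps, from $X_{a+1}/X_a$ to $V\otimes k$. By (F3), $\sum_a\dim U_a^G\le\dim V$.

Consider a solution that is trivial on $X_a$, and subtract a trivial solution so that it vanishes there. If $a\ge1$, condition 3 gives $\gamma(X^a,\cdot)=0$, because $X^a=\sigma X^{a-1}$. If $a=0$, we impose $\gamma(X^0,X^0)=0$. This takes at most $(re_0)^2\dim V$ conditions, which is negligible. In either case $\omega$ is symmetric on $X_{a+1}$.

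By condition 1, the map $u\mapsto\omega(u,u)$ now belongs to $U_a^G$. If it is zero, then $\omega$ is alternating on $X_{a+1}$, and so is the polar form of a quadratic form vanishing on $X_a$. After subtracting the corresponding trivial solution, $\varphi$ defines a cocycle with values in $U_a$. If that cocycle is a coboundary, the solution is trivial on $X_{a+1}$.

Up to negligible error, the required dimension is therefore at most
$$\sum_a\bigl(\dim U_a^G+\dim H^1(G,U_a)\bigr)\le\langle X,V\rangle+2\dim V.\qquad∎$$

Let $V_1,V_2,\dots$ be the chief factors in the regular $p$-layers, and let $m$ be their total dimension. Each new term of the series is the kernel of a $G$-map to some $V_i$. A quotient of a regular layer is regular, so these maps form a space of dimension at most $\sum_{j<i}\langle V_j,V_i\rangle+O(\varepsilon\ell\dim V_i)$. Also $\langle V_i,V_i\rangle\ge-\dim V_i$. So these layers cost at most
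$$\tfrac12\chi m^2\log p+O(\varepsilon\ell m\log p).\tag{4}$$
Summing over $p$ proves Theorem 2 for free groups.

## 6. The prime 3

Now let $G$ be nonfree and $p=3$. We add a whole layer at each step. Throughout this section, $V$ is the module of a regular 3-layer and $v=\dim V$. For kind II, write $V_0$ for the maximal submodule and $\bar V=V/V_0$.

### 6.1 Reduction to class two

**Lemma 7.** Let $Y=M/L$ be a regular 3-layer. There is a small submodule $V_1\le V$, with $\dim V_1\le\varepsilon v$, such that after negligibly many conditions on $\delta\in\mathcal H(L)$, the group $E_\delta/V_1$ has class at most 2 and exponent 3. If $Y$ has a head with $e>e_0$, then $V^L/V_1$ is central in this group.

*Proof.* Once the class is at most 2, the condition $\delta(u^3)=0$ on a lifted generator gives exponent 3.

If $V^L$ is small, it is central, and (F1) gives class at most 2. So assume that $V$ is of kind II and that $L$ centralises it. The action of $Y$ on $V$ is a $G$-map $Y\to\mathrm{Hom}(\bar V,V_0)$, and the target has no small composition factor. This settles $Y$ of kind I. For $Y$ of kind II, with head $W$, it shows that $Y_0$ centralises $V$.

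Write $E=E_\delta$ and $\bar E=E/V_0$. Each of the following implies that $E$ has class at most 2:

* **(α)** $Y$ centralises $V$, and $\bar E$ has class at most 2.
* **(β)** $E'\cap V\le V_0$.

Indeed, in both cases the triple commutator gives a $G$-map $E\to\mathrm{Hom}(Y',V_0)$. This map vanishes by (F1), applied first to $V$ and then to $Y$.

If $e>e_0$, take $V_1=[V,Y]$, and impose that the pairing $Y'\otimes W\to\bar V$ vanishes. This takes at most $v\dim Y'$ conditions. By (F2) both errors are as required, and (α) applies to $E/V_1$. So assume that $e\le e_0$.

Write $\bar V\otimes k=\bigoplus_\kappa V_\kappa$. Call two simple $kG$-modules *related*, written $\sim$, if their restrictions to $F_0$ share a constituent. By Clifford theory, each class has at most $q$ members, and their dimensions differ by a factor of at most $q$. If no $V_\kappa$ is related to any $W_a$ or $W_a^*$, then (α) holds.

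Otherwise the $V_\kappa$ have bounded dimension, and their number is within a bounded factor of $f$. By (E1), we may assume that $f$ is large in terms of $\varepsilon$.

The triple commutator of $\bar E$ is a map $W^{\otimes3}\to\bar V$. Its component $W_a\otimes W_b\otimes W_c\to V_\kappa$ vanishes unless $W_b\sim W_a^*$ and $W_c\sim V_\kappa$. By the Jacobi identity, a nonzero component also requires $W_a\sim V_\kappa$ or $W_b\sim V_\kappa$. So $O_\varepsilon(f)$ conditions make $\bar E$ have class at most 2. Impose them.

Put $X=Y/Y'$, and let $\Omega$ be the kernel of the commutator map $X\otimes X\to Y'$. Commutation in $\bar E$ gives a map $\psi_\delta:\Omega\to\bar V$, linear in $\delta$, and (β) says that $\psi_\delta=0$.

Extend scalars and put $\Omega_{ab}=\Omega\cap(X^a\otimes X^b)$. The module $\Omega/\sum\Omega_{ab}$ is a section of a sum of copies of $Y'$, so it is small. Hence $\psi_\delta$ is determined by its components $\Omega_{ab}\to V_\kappa$. Let $\Gamma_\kappa$ be the set of pairs $(a,b)$ for which this component is nonzero for some $\delta$ under consideration.

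If $(a,b)\in\Gamma_\kappa$ and $W_b\not\sim W_a^*$, then $\Omega_{ab}=X^a\otimes X^b$, so $W_b$ is a composition factor of $\mathrm{Hom}(X^a,V_\kappa)$. The same holds with $a$ and $b$ exchanged. Thus each index occurs in boundedly many pairs of $\Gamma_\kappa$. By Galois conjugacy, all the $\Gamma_\kappa$ have the same size.

If that size is at most $f^{3/4}$, then $O_\varepsilon(f^{7/4})$ conditions give (β), and this number is negligible.

Otherwise each $\Gamma_\kappa$ contains at least $f^{3/4}/O_\varepsilon(1)$ disjoint pairs. Choose indices independently with probability $f^{-1/4}$. With positive probability, the chosen set $S$ has size at most $2f^{3/4}$ and contains a pair $(a,b)$ from every $\Gamma_\kappa$. For such a pair, the Jacobi identity in a suitable $E_\delta$, which has class at most 3, gives
$$[V_\kappa,X]\le[[X^a,X^b],X]\le[\bar E',X^a]+[\bar E',X^b]\le[\bar V,W_a]+[\bar V,W_b].$$
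The last inclusion holds because $Y'\otimes X^a$ has no nonzero $F_0$-trivial quotient. Each $[\bar V,W_a]$ has bounded dimension, as only the $V_\kappa$ related to $W_a^*$ contribute. Hence $V_1=[V,Y]$ has dimension $O_\varepsilon(f^{3/4})$, and (α) applies to $E/V_1$. ∎

### 6.2 Constraints from commutators and centralisers

For $g\in\{x,y\}$ of order 3, put $\eta=g-1$. Let $j_1,j_2,j_3$ be the numbers of Jordan blocks of $g$ on $V$ of sizes $1,2,3$. Put $\rho=j_2+2j_3=\dim V\eta$. We indicate the dependence on $g$ only when needed.

Choose a $g$-invariant Sylow 3-subgroup $P$ of $K_3/N$. Let $3^{z(L)}$ be the order of the centraliser of $g$ in the image of $P$ in $G/L$. This order does not decrease down the series. For a section $X=M/L$ of a covered layer, put
$$b(X)=\dim X-z(L)+z(M).$$
By counting cosets of the centraliser, exactly $3^{b(X)}$ elements of $X$ have the form $[h,g]$ with $h\in P$.

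Let $N_i$ be a term of the unrefined series. For each $g$ of order 3, let $C_g\ge N_i$ be a subgroup with $[C_g,g]\le N_i$. Put
$$A=\{\delta\in\mathcal H(N_i):\delta([c,g])\in V\eta\text{ for all such }g\text{ and all }c\in C_g\}.$$
For a chief factor $W=M/L$, let $\zeta(W)$ be the dimension of the image of $C_g\cap M$ in $W$. Define
$$D_g(W)=\begin{cases}(v-j_3)\dim W-j_2b(W)-j_1\zeta(W)&\text{if }g\text{ has order }3,\\ v\dim W-h_g(W,V)&\text{if }g\text{ has order }2.\end{cases}$$

**Lemma 8.** Summing over the chief factors $W$ of the covered 3-layers above $N_i$,
$$\dim A\le\sum_W\bigl(D_x(W)+D_y(W)-v\dim W\bigr)+O(\varepsilon\ell v).$$

*Proof.* Apply Lemma 7 to each layer, and consider a chief factor $W=M/L$ in it. Replace $V$ by $V/V_1$. By half exactness and Lemma 5(a), this changes the estimates by $O(\dim W\dim V_1)$. The extension $E=E_\delta$ of $W$ is a section of the extension of the whole layer, so it now has class at most 2 and exponent 3. If $W$ is large and $e(W)>e_0$, we also impose that $E$ is abelian, which is negligible by (F2). In all other cases $K_3$ centralises $W$.

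Send $\delta$ to the class of $E^+$ in $H^1(G,\mathrm{Hom}(W,V))$, pushing forward from $V^L$ if necessary. Suppose this class is zero. If $M$ centralises $V$, then $E$ splits by (E2). Otherwise $\delta$ takes values in $V_0$, either because $V^L=V_0$ or by (E2). Its class in $H^1(G,\mathrm{Hom}(W,V_0))$ then lies in a space of dimension at most $h^0(W,\bar V)$, and $E$ splits if this class also vanishes. This last error occurs only at heads, and is negligible.

It therefore suffices to show that, for the cocycles that occur, the value at $g$ lies in a space of dimension at most $D_g(W)$. Factoring out coboundaries and subtracting $h^0(W,V)$ then gives the stated summand. For $g$ of order 2, the number $D_g(W)$ is the dimension of the space of all cocycles on $\langle g\rangle$. So let $g$ have order 3.

*Commutators.* Let $h\in K_3$ satisfy $[h,g]\in M$. Put $a=\iota([h,g])$ and $a'=\iota([h^{-1},g])$, so that $a'^h=a^{-1}$. In $E^+$, the identity $aa^ga^{g^2}=1$ reads
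$$a\eta^2=-\tfrac12[a,a^g],$$
and likewise for $a'$. If $E$ is abelian, then $a\eta^2=0$.

Otherwise $h$ centralises $W$, so $a'\equiv-a\pmod V$. We claim that $[a',a'^g]=[a,a^g]$. This is clear if $V^L$ is central in $E$. If it is not, then $E'\le V_0$ is centralised by $h$. Conjugating by $h$ then proves the claim, since $g^h$ and $g$ act alike on $E/Z(E)$. So $(a-a')\eta^2=0$, and $a-a'\equiv2a\pmod V$.

In both cases the image of $[h,g]$ in $W$ lifts to $\ker\eta^2$. The same is therefore true on the span $B$ of these images, and $\dim B\ge b(W)$.

*Centralisers.* If $c\in C_g\cap M$, then $[\iota(c),g]\in V\eta$. So the image of $c$ in $W$ has a lift fixed by $g$.

The value of the cocycle at $g$ corresponds to the off-diagonal block $W\to V$ of $\eta$. Decompose $V$ into Jordan blocks. For each block, write $\varphi_1,\varphi_2,\ldots\in W^*$ for the coordinates of this map, starting at the top.

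* For a block of size 3, the relation $\eta^3=0$ gives $\varphi_1(w)+\varphi_2(w\eta)+\varphi_3(w\eta^2)=0$ for all $w\in W$.
* For a block of size 2, we have $\varphi_1(w)+\varphi_2(w\eta)=0$ for all $w\in B$.
* For a block of size 1, $\varphi_1$ vanishes on the image of $C_g\cap M$.

These conditions are independent, and they leave dimension at most $D_g(W)$. ∎

### 6.3 The cost of one layer

**Lemma 9.** Given the head (for kind II) and the conjugacy classes of the matrices of $x$ and $y$, there are at most $3^{c(V)+O_\varepsilon(v)}$ modules $V$, where
$$c(V)=\tfrac12\bigl(v^2-h_x(V,V)-h_y(V,V)\bigr).$$

*Proof.* Modules of kind I have bounded order, so let $V$ be of kind II, and put $w=\dim\bar V$. Fix the composition factors of $V_0$, at cost $O_\varepsilon(v)$. We count block triangular matrices with the prescribed diagonal blocks. We claim that for each $g$ there are at most $3^{\gamma_g+v}$, where
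$$2\gamma_g=\bigl(v^2-h_g(V,V)\bigr)-\bigl(w^2-h_g(\bar V,\bar V)\bigr).$$

For $g$ of order 2, these matrices form one conjugacy class under the block unitriangular group, and the claim follows.

For $g$ of order 3, build the matrix from $\bar V$ by adjoining one invariant line at a time. Let $\lambda_i$ be the current number of Jordan blocks of size at least $i$. To increase $\lambda_i$, the new linear functional must vanish on $\ker\eta\cap\operatorname{im}\eta^{i-1}$, which has dimension $\lambda_i$. So in dimension $a$ there are at most $3^{a-\lambda_i}$ choices. Sum the exponents, use $h_g=\sum_i\lambda_i^2$, and allow for at most $3^v$ sequences of indices $i$. This proves the claim.

The block unitriangular group has order $3^{(v^2-w^2)/2-O_\varepsilon(v)}$. It acts on the pairs of matrices with stabilisers of order at most $3^v$, because $V$ is monogenic. Divide, and apply (1). ∎

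Let $Y=N_i/N_{i+1}$ be a covered layer, with $Y^+=V$. Its bracket is determined by the inner automorphism induced by a generator. That automorphism lies in the image of $G$, so there are at most $n$ choices for it.

The quotient map $\phi:N_i\to Y$ is then determined modulo $Z(Y)$ by the action of $N_i$ on $Y$. So two candidates $\phi,\phi'$ differ by some $\delta\in\mathcal H(N_i)$ with central values.

For $g$ of order 3, put $z=z(N_i)$. Consider the centralisers of $g$ in the images of $P$ modulo $N_{i+1}$ and modulo $N_i$. The first maps onto a subgroup of the second, of index $3^s$ say. Then $z(N_{i+1})=z-s+v-\rho$, so
$$b(Y)=\rho+s.$$

If $s<j_1$, we specify the image of $P$ in $G/N_i$, in at most $n$ ways, and this subgroup of index $3^s$, in at most $\binom zs_3\le2\cdot3^{s(z-s)}$ ways. We let $C_g$ be its preimage in $G$. If $s\ge j_1$, we put $C_g=N_i$.

For $c\in C_g$, some element of $cN_i$ commutes with $g$ modulo $N_{i+1}$. Hence $\phi([c,g])=[a,g]$ for some $a\in Y$, and likewise $\phi'([c,g])=[a',g]$. Their central difference equals $[a'a^{-1},g]$, and so lies in $V\eta$. Thus $\delta\in A$, and Lemma 8 bounds the number of candidates.

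### 6.4 Summation

Let $\nu$ and $\beta_g$ be the sums of $\dim Y$ and of $b(Y)$ over the earlier covered 3-layers, and let $m$ be the final value of $\nu$. In this subsection costs are in base 3. We omit errors $O(\ell+\varepsilon\ell v)+O_\varepsilon(v)$ per layer, which total $O(\varepsilon\ell^2)$.

**The group $C_3*C_3$.** Let $3^{m+\mu}$ be the 3-part of $|F:N|$. If $s<j_1$, then $\sum_W\zeta(W)\ge z-s-\mu$. So the layer costs at most
$$c(V)+\nu v-\sum_g\bigl(\nu j_3+\beta j_2+(z-s)(j_1-s)^+-\mu j_1\bigr).\tag{5}$$

Since $V$ is monogenic, $\rho_x+\rho_y\ge v-1$. There are $O(\varepsilon\ell)$ layers, so the $-1$ affects only the omitted errors, and we compute as if $\rho_x+\rho_y\ge v$. As $\rho\le\frac23(v-j_1)$, we get $\rho_g\ge v/3$ and $\sum_gj_1\le v/2$.

Put $\theta_g=\nu/2-\beta_g$. The layer changes $\theta_g$ by
$$\Delta_g=v/2-\rho-s=(j_1-j_3)/2-s.$$
Thus $\Delta_g\le v/6$ and $\Delta_x+\Delta_y\le0$. Summing gives $\theta_g\le\nu/6$ and $\theta_x+\theta_y\le0$. We now estimate the parts of (5).

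First, $\nu j_3+\beta j_2=\nu\rho/2-\theta j_2$. So
$$\nu v-\sum_g(\nu j_3+\beta j_2)\le\tfrac12\nu v+\tfrac12v\max_g\theta_g^+.$$

Second, $z\ge\nu-\beta=\nu/2+\theta\ge4\theta$, and $j_1-s\ge2\Delta$. So
$$z(j_1-s)^+\ge8\theta^+\Delta^+=4\bigl((\theta^++\Delta^+)^2-(\theta^+)^2\bigr)-4(\Delta^+)^2.$$

Third, $h_g(V,V)=\sum_i\lambda_i^2\ge v^2/3+2j_1^2/3$. So $c(V)\le v^2/6-\sum_gj_1^2/3$.

Finally, consider the quantity
$$4(\Delta^+)^2+s(j_1-s)^+-j_1^2/3.$$
It is nonpositive if $\Delta\le0$. The case $\Delta>0$ occurs for at most one $g$. Then $s\le j_1/2-\Delta$, so $s(j_1-s)\le j_1^2/4-\Delta^2$, and the quantity is at most $3\Delta^2\le v^2/12$.

Hence (5) is at most
$$\frac{\nu v}2+\frac{v^2}4+\frac{\mu v}2+\frac v2\max_g\theta_g^+-4\sum_g\bigl((\theta_g^++\Delta_g^+)^2-(\theta_g^+)^2\bigr).$$

Let $\Theta\ge0$ be the largest value ever taken by $\theta_x$ or $\theta_y$. Summed over the layers, the fourth term is at most
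$$\frac12\int_0^m\min(\Theta,\nu/6)\,d\nu=\frac{\Theta m}2-\frac{3\Theta^2}2,$$
and the last term is at most $-4\Theta^2$. The total cost is therefore at most
$$\frac{m^2}4+\frac{\mu m}2+\frac{\Theta m}2-\frac{11\Theta^2}2\le\frac{23}{88}m^2+\frac{\mu m}2\le\frac{23}{88}(m+\mu)^2.$$
Since $3^7>2^{11}$, we have $\log3>11/7>6\cdot\frac{23}{88}$. So in bits the cost is at most
$$\tfrac16\bigl((m+\mu)\log3\bigr)^2.\tag{6}$$

**The group $C_2*C_3$.** Here we always take $C_y=N_i$. One of the spaces $V(x\pm1)$ has dimension at most $v/2$, and its sum with $V\eta$ has codimension at most 1. So $\rho\ge v/2-1$. Up to omitted errors, $\beta\ge\nu/2$, and hence $\nu j_3+\beta j_2\ge\nu v/4$.

The form $(W,V)=\dim W\dim V-h_x(W,V)$ is symmetric and biadditive, and $(V,V)\le v^2/2$. By Lemmas 8 and 9, the layer costs at most
$$\sum_W(W,V)+\tfrac12(V,V)-\nu v/4-v^2/6.$$
The total is at most $m^2/4-m^2/8=m^2/8$. As $\log3>3/2$, in bits this is at most
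$$\tfrac1{12}(m\log3)^2.\tag{7}$$

## 7. The prime 2 for the modular group

Let $G=C_2*C_3$, $p=2$, $K=K_2$ and $\eta=x-1$. Let $X=M/L$ be an elementary abelian section of a covered layer. Define $B(X)$ to be the span of the elements $[h,x]L$ with $h\in K$ and $[h,x]\in M$, and put $b(X)=\dim B(X)$. Then $X\eta\le B(X)\le\ker\eta$. Also $b(X)$ is at least the sum of $b$ over a chief series of $X$.

We add one chief factor $V=N_i/N_{i+1}$ at a time. Put $v=\dim V$, $b=b(V)$ and $\rho=\dim V\eta$. Specify $B(V)$. Since $2\rho(v-\rho)=v^2-h_x(V,V)$, inequality (1) shows that this costs at most
$$(b-\rho)(v-b-\rho)+2\le b(v-b)-\tfrac12h_y(V,V)+O(v).\tag{8}$$

Put $C=\{c\in K:[c,x]\in N_i\}$. The quotient map $N_i\to V$ lies in
$$A=\{\delta\in\mathcal H(N_i):\delta([c,x])\in B(V)\text{ for all }c\in C\}.$$
Let $Z(X)$ be the image of $C\cap M$ in $X$.

**Increments.** In $E_\delta$, the defining generators of $B(X)$ have lifts inverted by $x$. The elements of $Z(X)$ have lifts fixed by $x$ modulo $B(V)$. If $E_\delta$ is elementary abelian, the off-diagonal block of $x$ therefore maps $B(X)$ into $V\eta$, and maps $Z(X)$ into $B(V)$.

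Decompose $V$ into $\rho$ blocks of size 2, $b-\rho$ blocks of size 1 inside $B(V)$, and $v-b-\rho$ further blocks of size 1. Counting conditions as in Lemma 8 bounds the increment of $X$ by
$$(v-\rho)\dim X-(b-\rho)b(X)-(v-b-\rho)\dim Z(X)-h_y(X,V).\tag{9}$$

The proof of Lemma 6 reduces each layer $Y$ to such extensions, except in its "remaining case". In that case $K$ centralises the head, and we cut $Y$ at $[Y,K]$ instead of at $Y'$. Note that $Y'\le[Y,K]\le Y_0$.

The preimage of $[Y,K]$ in $E_\delta$ is again elementary abelian. If $V$ is small, the preimage of $Y_0$ is central. Each $h\in K$ then centralises $E_\delta'V$, and so fixes all squares. This gives $[a,h]^2=1$ for all $a\in E_\delta$. If $V$ is large, apply this argument to $Y$ itself, and note that the commutator and power maps from $[Y,K]$ to $V$ vanish.

The quotient $X=Y/[Y,K]$ is centralised by $K$, so the elements $[h,x]$ in $X$ already form the whole subspace $B(X)$. In the notation of Lemma 6, our constraints are
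$$\varphi_x(u)+\omega(u,u)\in V\eta\quad(u\in B(X)),\qquad\varphi_x(u)\in B(V)\quad(u\in Z(X)).$$
These are identities of quadratic forms on subspaces, so they persist over $k$. They also hold for the trivial solutions.

When the cocycle with values in $U_a$ is formed, $\omega$ vanishes on $X_{a+1}$. So that cocycle satisfies the linear constraints above, for the subspaces of $X_{a+1}/X_a$ induced by $B(X)$ and $Z(X)$. Summing over $a$ gives (9) again, up to negligible error.

**The size of the centraliser.** Let $\beta$ and $\zeta$ be the sums of $b(W)$ and of $\dim W-b(W)$ over the earlier chief factors $W$ of covered 2-layers. Let $2^{\ell_0}$ be the product of the orders of the nonabelian factors of the series. We claim that
$$\sum_W\dim Z(W)\ge\zeta-\ell_0/3-O(\varepsilon\ell).\tag{10}$$

Follow the centraliser of $x$ in the image of $K$ down the series. At a step with kernel $S$, the new centraliser maps onto a subgroup of the old one. Its index $\tau$ is the length of an orbit on the $S$-classes of elements of order at most 2 in $xS$. The sum over the earlier $W$ drops by at most the logarithm of the 2-part of $\tau$.

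* If $S=W$ lies in a covered 2-layer, then $\log\tau\le b(W)-\dim W\eta$. The new summand is $\dim W-\dim W\eta$. So the net gain is at least $\dim W-b(W)$.
* If $|S|$ is odd, then $\tau=1$.
* In a thin layer, $\tau\le|H^1(\langle x\rangle,S)|\le2^{\mathrm{rank}\,S}$. Uncovered layers lose $o(\ell)$ in total.
* If $S=T^k$, the action on classes factors through $\mathrm{Out}(T)\wr\mathrm{Sym}(k)$. By (S1), the 2-part of $\tau$ is at most $|S|^{1/3}$ unless $T$ is $A_5$ or $A_6$. For these two groups, each coset of $T$ in $\mathrm{Aut}\,T$ contains at most two $T$-classes of elements of order at most 2. So $\tau\le2^k\le|S|^{1/3}$.

This proves (10).

**Summation.** By (8)–(10), up to an error $O(\varepsilon\ell v)$, the factor $V$ costs at most
$$\beta(v-b)+\zeta b+b(v-b)+\frac{\ell_0}3(v-b)-\sum_Wh_y(W,V)-\tfrac12h_y(V,V).$$
The first three terms are exactly the increase in $\beta\zeta$. Now let $\beta$ and $\zeta$ have their final values, and put $m=\beta+\zeta$. By Cauchy–Schwarz, the terms in $h_y$ sum to at least $m^2/6$. So the total cost is at most
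$$\Bigl(\beta+\frac{\ell_0}3\Bigr)\zeta-\frac{m^2}6\le\frac14\Bigl(m+\frac{\ell_0}3\Bigr)^2-\frac{m^2}6\le\frac{(m+\ell_0)^2}{12}.\tag{11}$$

## 8. Conclusion of the proof

For $C_3*C_3$, use (4) for $p\ne3$ and (6) for $p=3$. For $C_2*C_3$, use (4) for $p\ge5$, (7) for $p=3$ and (11) for $p=2$.

In each case the prime $p$ costs at most $\chi\ell_p^2/2$, where the numbers $\ell_p\ge0$ satisfy $\sum_p\ell_p\le\ell$. All errors together are $O(\varepsilon\ell^2)$. Hence
$$\log s_n(G)\le\tfrac12\chi\ell^2+O(\varepsilon\ell^2)$$
for large $n$. Letting $\varepsilon\to0$ proves Theorem 2, and Theorem 1 follows by §3. ∎
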